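\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Tor}{\mathcal{I}}

\newtheorem*{maintheo}{Main Theorem}
\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem*{Conjecture}{Conjecture}
\newtheorem*{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}

\title{An exponential lower bound for the degree of a faithful representation of the mapping class group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract.} The braid groups and the Artin groups of type $D_n$ have faithful linear representations of quadratic degree. We show that the mapping class groups which contain them have nothing comparable: in genus $g$, a faithful complex representation has degree at least $2^{g-2}$. Below that degree, pushing a boundary component around the surface always acts unipotently. We also show that, for closed surfaces and up to a degree that grows faster than any power of $g$, every irreducible representation comes from a rational representation of $\Sp_{2g}(\C)$.

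\section{Introduction}

\subsection{Definitions and history}

Bigelow \cite{BIG} and Krammer \cite{KR} proved that the Lawrence--Krammer representation of the braid group on $n$ strands is faithful. Its degree is $\frac{n(n-1)}{2}$. Cohen and Wales \cite{CW} and Digne \cite{DI} extended this to the Artin groups of finite type. In type $D_n$ the faithful representation has degree $n(n-1)$, and Levaillant \cite{LEV} found the values of its parameters for which it is reducible.

These groups lie inside mapping class groups. The \emph{mapping class group} $\Mod(S)$ of a compact connected oriented surface $S$ is the group of isotopy classes of orientation preserving homeomorphisms that fix $\partial S$ pointwise. Perron and Vannier \cite{PV} showed that sending the standard generators to Dehn twists embeds the Artin group $\mathcal A(D_n)$ in the mapping class group of a surface of genus $\lfloor\frac{n-1}{2}\rfloor$. Whether $\Mod(S)$ is itself linear is the main question that the work of Bigelow and Krammer left open. Their representation gives a positive answer for the closed surface of genus two \cite{BB}. For genus $g\geq3$ the answer is not known, and one may hope for a representation in the style of Lawrence--Krammer and Cohen--Wales, of degree polynomial in $g$.

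Representations of small degree have been studied closely. The first result is the following.

\begin{thm}[Franks--Handel \cite{FH}, Korkmaz \cite{KO}]
If $S$ has genus $g\geq 3$, every complex representation of $\Mod(S)$ of degree less than $2g$ is trivial.
\end{thm}

Korkmaz also showed that in degree $2g$ the only non-trivial representation is the action on homology, and that no representation of degree at most $3g-3$ is faithful. Kasahara \cite{KA} treated the degree $2g+1$, and Kaufmann, Salter, Zhang and Zhong \cite{KSZZ} the degrees up to $4g-4$. To our knowledge, all earlier classification results, and all earlier lower bounds for the degree of a faithful representation, are linear in $g$. We prove an exponential lower bound, and we carry the classification beyond every polynomial range. We do not decide whether $\Mod(S)$ is linear.

\subsection{Notations and main results}

Surfaces are compact, connected and oriented, and curves are simple closed curves. Representations are complex and finite dimensional.

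\begin{maintheo}
Let $S$ be a surface of genus $g\geq3$, with or without boundary. Every faithful representation of $\Mod(S)$ has degree at least $2^{g-2}$.
\end{maintheo}

The proof locates part of the kernel. Let $\partial$ be a boundary component of a surface $F$, and let $\widehat F$ be obtained by gluing a disc to $\partial$. The \emph{pushing group} of $\partial$ is the kernel $P$ of $\Mod(F)\to\Mod(\widehat F)$. We write $I(G)$ for the augmentation ideal of $\C[G]$, and $\gamma_1G=G$, $\gamma_{i+1}G=[\gamma_iG,G]$ for the lower central series. A group \emph{acts unipotently} on $V$ if a power of its augmentation ideal annihilates $V$. When $F\subseteq S$, we let $\Mod(F)$ act on representations of $\Mod(S)$ by extending homeomorphisms by the identity.

\begin{theo}\label{push}
Let $S$ have genus $g\geq3$ and let $V$ be a representation of $\Mod(S)$ of degree less than $2^{g-2}$. Let $F\subseteq S$ be a subsurface of genus at least $g-1$, and let $P$ be the pushing group of a boundary component of $F$. Then
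$$I(P)^{(g-1)(g-2)/2}\,V=0 .$$
\end{theo}

A \emph{handle} is a subsurface of genus one with one boundary component. If $F$ has genus $h$ and at most one boundary component, the \emph{Torelli group} $\Tor(F)$ is the kernel of the action $\Mod(F)\to\Sp_{2h}(\Z)$ on $H_1(F;\Z)$. We call a representation of $\Mod(F)$ \emph{symplectic} if it is the composite of this map with a rational representation of $\Sp_{2h}(\C)$.

\begin{theo}\label{sub}
Let $S$ be closed of genus $g\geq3$, let $Y$ be the complement of a handle, and let $V$ be a representation of $\Mod(S)$ of degree less than $2^{g-2}$. Then $\Tor(Y)$ acts unipotently on $V$, and all the composition factors of $V$ under $\Mod(Y)$ are symplectic.
\end{theo}

In a smaller range there is no need to remove a handle.

\begin{theo}\label{class}
Let $S$ be closed of genus $g$, and let $k\geq1$ satisfy $3k(k+1)<2g$. Let $V$ be a representation of $\Mod(S)$ of degree less than $\big(2\lfloor g/k\rfloor\big)^k$. Then $\Tor(S)$ acts unipotently on $V$, and all the composition factors of $V$ are symplectic.
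\end{theo}

For $k=2$ this covers all degrees less than $(g-1)^2$ when $g\geq10$. For each fixed $e$ and all large $g$, it shows that every irreducible representation of degree at most $g^e$ is symplectic. We record two consequences of Theorem \ref{push}.

\begin{coro}\label{artin}
Let $n\geq7$, and let $S$ be the Perron--Vannier surface of type $D_n$, of genus $g=\lfloor\frac{n-1}{2}\rfloor$. A representation of $\Mod(S)$ of degree less than $2^{g-2}$ is not faithful on $\mathcal A(D_n)$. In particular, the faithful Cohen--Wales representation is not a subquotient of its restriction.
\end{coro}

\begin{coro}\label{local}
Let $S$ be closed of genus $g\geq3$. An irreducible representation of $\pi_1(S)$ of degree $r$, with $r^2<2^{g-2}$, whose conjugacy class is fixed by $\Mod(S)$, is trivial.
\end{coro}

Corollary \ref{local} may be compared with the theorem of Landesman and Litt \cite{LL}, which assumes only that the orbit is finite and obtains a finite image when $r<\sqrt{g+1}$.

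The bounds in Theorems \ref{push} and \ref{sub} cannot be better than exponential. Indeed, for $S$ closed, the permutation representation on $H_1(S;\Z/2)$ has degree $4^g$, and a non-separating twist acts on it with order two. We expect Theorem \ref{class} to hold in an exponential range as well, but we have not proved this.

\begin{Conjecture}
If $S$ is closed of genus $g\geq3$, every irreducible representation of $\Mod(S)$ of degree less than $2^{g-2}$ is symplectic.
\end{Conjecture}

Several ideas below have earlier sources. Restriction to commuting subsurface groups is the basic tool of \cite{FH} and \cite{KO}. Our notion of depth imitates the degree of a polynomial functor, due to Eilenberg and Mac Lane. Our linear vectors imitate the classes of curves in the homology of the unit tangent bundle, whose mapping class group action was studied by Trapp \cite{TR}. The use of commutators of bounded support in \S4.2 follows Church, Ershov and Putman \cite{CEP}.

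In \S2 we show that small degree forces a product of twist operators to vanish, and we use this to construct vectors that depend linearly on a system of curves. In \S3 we show that each push removes one curve from such a vector, and we deduce Theorem \ref{push} and the Main Theorem. The remaining statements are proved in \S4.

\section{Construction}

\subsection{Twists and cut systems}

We write $T_a$ for the Dehn twist about $a$, and we put
$$N_a=T_a-1 .$$
The sign of the intersection form is chosen so that $T_y[x]=[x]+\langle x,y\rangle[y]$ in homology. A \emph{cut system} $a=(a_1,\dots,a_j)$ is a sequence of disjoint oriented curves whose union does not separate the surface. We denote by $\Mod(S,a)$ the subgroup that preserves each oriented curve $a_i$.

We use the following standard facts, all found in \cite[Chapters 1 and 3--6]{FM}.

\begin{itemize}
\item[(F1)] $\Mod(S)$ is transitive on cut systems of a given size. It is also transitive on pairs $(x,y)$ of curves meeting once, with $x$ oriented. The group $\Mod(S,a)$ is the image of the mapping class group of $S$ cut along $a$.

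\item[(F2)] In genus at least $2$, $\Mod(S)$ is generated by the twists about non-separating curves. It is also generated by the boundary twists together with the twists about a finite set of non-separating curves, any two of which meet at most once.

\item[(F3)] In genus at least $3$, $\Mod(S)$ is perfect. Any two non-separating curves are joined by a sequence of curves in which consecutive terms meet once.

\item[(F4)] If $a$ and $e$ meet once and $\langle a,e\rangle=1$, then $T_aT_eT_a=T_eT_aT_e$, the class $T_aT_e$ carries $a$ to $e$, and $(T_aT_e)^3$ reverses both curves.

\item[(F5)] In genus at least $2$, the pushing group $P$ of $\partial$ is a central extension of $\pi_1(\widehat S)$ by $\langle T_\partial\rangle$. A simple loop, or its inverse, lifts to $T_\beta T_{\beta'}^{-1}$, where $\beta$ and $\beta'$ run on the two sides of the loop and bound a pair of pants with $\partial$.
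\end{itemize}

In a surface $S$ of genus $g$ we fix disjoint handles $X_1,\dots,X_g$. In $X_i$ we fix oriented curves $a_i$ and $e_i$ meeting once, with $\langle a_i,e_i\rangle=1$.

\begin{Lemma}\label{triv}
Let $F$ have genus at least $3$, and let $a,e\subset F$ meet once. If $T_a$ and $T_e$ act in the same way on a representation $W$ of $\Mod(F)$, then $W$ is trivial.
\end{Lemma}

\begin{proof}
By (F1), the same holds for every pair of curves meeting once. By (F3), all non-separating twists then act in the same way. The image of $\Mod(F)$ is therefore cyclic by (F2), and it is perfect by (F3).
\end{proof}

\subsection{Degree and depth}

\begin{Definition}
Let $1\leq k\leq g$. A representation $V$ of $\Mod(S)$ has \emph{depth less than $k$} if $N_{a_1}N_{a_2}\cdots N_{a_k}V=0$.
\end{Definition}

By (F1), the same identity then holds for every cut system of size $k$. So the property passes to subquotients, and to the restriction to any subsurface of genus at least $k$. In genus at least $2$, a representation of depth less than $1$ is trivial.

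\begin{Proposition}\label{depth}
A representation $V$ of $\Mod(S)$ has depth less than $k$ in each of the following cases.
\begin{itemize}
\item[(i)] $g\geq k+2$ and $\dim V<2^k$.
\item[(ii)] $h=\lfloor g/k\rfloor\geq3$ and $\dim V<(2h)^k$.
\end{itemize}
\end{Proposition}

\begin{proof}
(i) Let $\mathcal B_i\subseteq\mathrm{End}(V)$ be the algebra generated by $T_{a_i}$ and $T_{e_i}$. These algebras commute with one another. Let $J_i$ be the ideal of $\mathcal B_i$ generated by the elements $(1-f)xf$, where $x\in\mathcal B_i$ and $f\in\mathcal B_i$ is an idempotent. We claim that
$$D_i:=T_{a_i}-T_{e_i}\in J_i .$$
Idempotents lift from $\mathcal B_i/J_i$ to $\mathcal B_i$, so every idempotent of $\mathcal B_i/J_i$ is central. This quotient is therefore a product of local algebras, and its group of units is nilpotent. By the braid relation, the images of $T_{a_i}$ and $T_{e_i}$ are conjugate in the group that they generate. That group is nilpotent with cyclic abelianization, so it is cyclic and the two images are equal. This proves the claim.

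Suppose that $D_1\cdots D_k\neq0$. Then $J_1\cdots J_k\neq0$, so there are idempotents $f_i\in\mathcal B_i$ and elements $x_i=(1-f_i)x_if_i$ of $\mathcal B_i$ with $x_1\cdots x_k\neq0$. Choose $v\in f_1\cdots f_kV$ with $x_1\cdots x_kv\neq0$. For each subset $\Sigma$ of $\{1,\dots,k\}$, the vector $\big(\prod_{i\in\Sigma}x_i\big)v$ is non-zero and lies in the image of the idempotent
$$\prod_{i\in\Sigma}(1-f_i)\prod_{i\notin\Sigma}f_i .$$
These $2^k$ idempotents are orthogonal, which contradicts $\dim V<2^k$. Hence $D_1\cdots D_k=0$.

We now replace the $D_i$ by the $N_{a_i}$, one at a time. Assume that $D_i$ annihilates
$$W=N_{a_1}\cdots N_{a_{i-1}}D_{i+1}\cdots D_kV .$$
Let $F$ be the complement of the handles $X_l$ with $l\leq k$ and $l\neq i$. Its genus is $g-k+1\geq3$, and $W$ is invariant under $\Mod(F)$. By Lemma \ref{triv} this action is trivial, so $N_{a_i}W=0$. After $k$ steps we obtain $N_{a_1}\cdots N_{a_k}V=0$.

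(ii) Choose $k$ disjoint subsurfaces of genus $h$, each with one boundary component, and let $G_1,\dots,G_k$ be their mapping class groups. Since $G_i$ is perfect, $I(G_i)^2=I(G_i)$. The module $M=I(G_1)\cdots I(G_k)V$ thus satisfies $I(G_i)M=M$ for every $i$.

If $M\neq0$, it has an irreducible quotient $U_1\otimes\dots\otimes U_k$ under $G_1\times\dots\times G_k$, and no $U_i$ is trivial. The theorem of Franks--Handel and Korkmaz gives $\dim V\geq(2h)^k$, a contradiction. So $M=0$. It remains to choose one non-separating curve in each of the $k$ subsurfaces.
\end{proof}

\subsection{Construction of linear vectors}

Put $\pi_i=-N_{a_i}N_{e_i}$. These operators commute with one another.

\begin{Definition}
Let $a$ be a cut system consisting of $j$ of the curves $a_1,\dots,a_g$. A vector $v\in V$ is \emph{linear along $a$} if it is fixed by $\Mod(S,a)$ and $\pi_iv=v$ for each curve $a_i$ of the system. We then say that $v$ is \emph{$j$-linear}.
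\end{Definition}

A $0$-linear vector is simply an invariant vector. The model to keep in mind is $[a_1]\otimes\dots\otimes[a_j]\in H_1(S;\C)^{\otimes j}$.

\begin{Proposition}\label{exist}
Let $j\geq1$ and $g\geq j+2$, and let $V$ have depth less than $j+1$. Put $L=N_{a_1}\cdots N_{a_j}V$.
\begin{itemize}
\item[(i)] Every vector of $\pi_1\cdots\pi_jL$ is linear along $a=(a_1,\dots,a_j)$.
\item[(ii)] If $\pi_1\cdots\pi_jL=0$, then $L=0$, that is, $V$ has depth less than $j$.
\end{itemize}
\end{Proposition}

\begin{proof}
The surface cut along $a$ has genus at least $2$. If $c$ is a non-separating curve in it, then $(a_1,\dots,a_j,c)$ is a cut system, so $N_cL=0$. By (F1) and (F2), the group $\Mod(S,a)$ fixes $L$ pointwise.

Fix $i\leq j$, and write $A=N_{a_i}$ and $E=N_{e_i}$. Let
$$V_i=\prod_{l\leq j,\ l\neq i}N_{a_l}\,V .$$
This space is invariant under $\Mod(X_i)$, and $AV_i=L$. Since $T_{a_i}$ fixes $L$, we have $A^2=0$ on $V_i$. Conjugating by the element $T_{a_i}T_{e_i}T_{a_i}$, which exchanges $A$ and $E$, we get $E^2=0$ on $V_i$. Expanding the braid relation now gives
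\begin{equation}\label{braid}
A+AEA=E+EAE\qquad\text{on }V_i .
\end{equation}

(i) Multiply (\ref{braid}) on the left by $AE$. We obtain $AEA+AEAEA=0$ on $V_i$, which says that $\pi_i^2=\pi_i$ on $L$. Moreover $\pi_iL\subseteq AV_i=L$. So the $\pi_i$ are commuting idempotents of $L$, and (i) follows.

(ii) It is enough to show that $\pi_1\cdots\pi_iL=0$ implies $\pi_1\cdots\pi_{i-1}L=0$. Put $W=\pi_1\cdots\pi_{i-1}V_i$. This is a subspace of $V_i$, and $AW=\pi_1\cdots\pi_{i-1}L$. It is invariant under $\Mod(F)$, where $F$ is the complement of the handles $X_l$ with $l\leq j$ and $l\neq i$.

The hypothesis says that $AEA=0$ on $W$. By conjugation $EAE=0$ on $W$, and then (\ref{braid}) gives $A=E$ on $W$. The genus of $F$ is $g-j+1\geq3$, so $W$ is trivial by Lemma \ref{triv}. Hence $AW=0$.
\end{proof}

\section{Unfaithfulness}

\subsection{Action of a twist on a linear vector}

Let $v$ be linear along $(a_1,\dots,a_j)$, with $1\leq j\leq g-1$. Let $F$ be the surface $S$ cut along $a_2,\dots,a_j$. Its genus is at least $2$. For an oriented non-separating curve $x$ of $F$, we define
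$$v(x)=\varphi v,\qquad\text{where }\varphi\in\Mod(F)\text{ carries }a_1\text{ to }x .$$
Such a $\varphi$ exists by (F1). The result does not depend on $\varphi$, because $v$ is fixed by $\Mod(S,a)$. We have $\psi\,v(x)=v(\psi x)$ for all $\psi\in\Mod(F)$.

\begin{Lemma}\label{PL}
For all oriented non-separating curves $x$ and $y$ of $F$,
\begin{equation}\label{pl}
N_y\,v(x)=\langle x,y\rangle\,v(y).
\end{equation}
\end{Lemma}

\begin{proof}
If $x$ and $y$ are disjoint or equal, then $T_y$ fixes $x$ and both sides vanish.

Next we treat curves that meet once. Write $a=a_1$ and $e=e_1$. Using (F4), $T_av=v$ and $N_aN_ev=-v$, we find
$$v(e)=T_aT_ev=v+N_ev+N_aN_ev=N_ev .$$
Consequently
$$T_av=v,\qquad T_ev=v+v(e),\qquad T_av(e)=v(e)-v,\qquad T_ev(e)=v(e).$$
These are the formulas for the action on the homology of the handle, so $(T_aT_e)^3v=-v$. By (F4), reversing the orientation of a curve $x$ therefore changes the sign of $v(x)$. Together with $N_ev(a)=v(e)$ and (F1), this proves (\ref{pl}) whenever $x$ and $y$ meet once.

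Now let $\mathcal G$ be a finite set of oriented curves of $F$ as in (F2). Let $\mathcal X$ be the set of those $x$ for which (\ref{pl}) holds for every $y\in\mathcal G$. We have just shown that $\mathcal G\subseteq\mathcal X$. If $x\in\mathcal X$ and $z\in\mathcal G$, then
$$v(T_z^{\pm1}x)=v(x)\pm\langle x,z\rangle v(z),\qquad [T_z^{\pm1}x]=[x]\pm\langle x,z\rangle[z].$$
Applying $N_y$ to the first equality and comparing with the second, we see that $T_z^{\pm1}x\in\mathcal X$. Boundary twists do not move curves. So $\mathcal X$ is invariant under $\Mod(F)$, and it contains every oriented non-separating curve. Finally, (\ref{pl}) is preserved when an element of $\Mod(F)$ is applied to $x$ and $y$ together. It therefore holds for every $y$.
\end{proof}

\subsection{Action of the pushing group}

In this part $S$ has a boundary component $\partial$, with pushing group $P$.

\begin{Lemma}\label{drop}
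If $v$ is $j$-linear and $0\leq j\leq g-1$, then $I(P)^{j+1}v=0$.
\end{Lemma}

\begin{proof}
We use induction on $j$. For $j=0$ the vector $v$ is invariant. Let $j\geq1$, and number the handles so that $v$ is linear along $a=(a_1,\dots,a_j)$.

For $i\leq j$, join $e_i$ to $\partial$ by an arc that avoids $a_i$ and all the other handles. Let $e_i'$ be the band sum of $e_i$ and $\partial$ along this arc, oriented parallel to $e_i$, and put
$$p_i=T_{e_i}T_{e_i'}^{-1}\in P .$$
The group $\pi_1(\widehat S)$ is generated by the loops that avoid $a$, together with the $j$ loops obtained by joining the $e_i$ to the base point along these arcs. By (F5), the group $P$ is therefore generated by $P\cap\Mod(S,a)$ and $p_1,\dots,p_j$.

The elements $p-1$, for $p$ in a generating set, generate $I(P)$ as a left ideal. Since $\Mod(S,a)$ fixes $v$, we get
$$I(P)^{j+1}v=\sum_{i=1}^{j}I(P)^j\,(p_i-1)v .$$
It is thus enough to show that each $(p_i-1)v$ is $(j-1)$-linear. We may take $i=1$.

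We use the notation of \S3.1. Each of the disjoint curves $e_1$ and $e_1'$ meets $a_1$ once, so both are non-separating in $F$. By Lemma \ref{PL},
$$w:=(p_1-1)v=v(e_1)-v(e_1').$$
The class $[e_1]-[e_1']$ is $\pm[\partial]$, so its intersection number with every closed curve is zero. For every non-separating curve $y$ of $F$, Lemma \ref{PL} gives
$$N_yw=\big(\langle e_1,y\rangle-\langle e_1',y\rangle\big)\,v(y)=0 .$$
By (F1) and (F2), the vector $w$ is fixed by $\Mod\big(S,(a_2,\dots,a_j)\big)$. For $2\leq i\leq j$, the class $p_1$ is supported away from $X_i$, so it commutes with $\pi_i$, and $\pi_iw=w$. Hence $w$ is linear along $(a_2,\dots,a_j)$.
\end{proof}

\begin{Proposition}\label{unip}
Let $k\geq1$ and $g\geq k+1$, and put $m=\frac{k(k+1)}{2}$. If $V$ has depth less than $k$, then $I(P)^mV=0$. In particular $\gamma_mP$ acts trivially on $V$.
\end{Proposition}

\begin{proof}
We use induction on $k$. For $k=1$ the representation is trivial. Let $k\geq2$, and apply Proposition \ref{exist} with $j=k-1$. Let $V'$ be the subrepresentation generated by $\pi_1\cdots\pi_jL$.

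By part (i) of that proposition and Lemma \ref{drop}, the ideal $I(P)^k$ annihilates a set of generators of $V'$. Since $P$ is normal in $\Mod(S)$, it annihilates $V'$. By part (ii), applied to $V/V'$, this quotient has depth less than $k-1$. By induction $I(P)^{k(k-1)/2}V\subseteq V'$, and so $I(P)^mV=0$.

The last assertion holds because $p-1\in I(P)^m$ for all $p\in\gamma_mP$.
\end{proof}

\subsection{Proof of the Main Theorem}

We first prove Theorem \ref{push}. Put $k=g-2$. By Proposition \ref{depth}(i), the representation $V$ has depth less than $k$, and so does its restriction to $\Mod(F)$. The genus of $F$ is at least $k+1$, so Proposition \ref{unip} applies to $F$. This is Theorem \ref{push}.

Now let $Y\subset S$ be a subsurface of genus $g-1$ with one boundary component, and let $P$ be the pushing group of that component. The complement of $Y$ is connected and has genus one, so $\Mod(Y)\to\Mod(S)$ is injective \cite[Theorem 3.18]{FM}. By (F5), the group $P$ maps onto the fundamental group of a closed surface of genus $g-1\geq2$, so it is not nilpotent.

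If $\dim V<2^{g-2}$, Theorem \ref{push} shows that the non-trivial group $\gamma_mP$, with $m=\frac{(g-1)(g-2)}{2}$, acts trivially on $V$. Hence $V$ is not faithful.\hfill$\square$

\section{End of the proofs of the Theorems}

\subsection{The Torelli group of the complement of a handle}

In \S4.1 and \S4.2 the surface $S$ is closed.

\begin{Proposition}\label{tor}
Let $2\leq k\leq g-2$ and $m=\frac{k(k+1)}{2}$. Let $V$ have depth less than $k$, and let $Y$ be the complement of a handle. Then every non-separating twist acts unipotently on $V$, and $\gamma_m\Tor(Y)$ acts trivially.
\end{Proposition}

\begin{proof}
All handles are equivalent under $\Mod(S)$, so we may assume that $Y$ is the complement of $X=X_g$. Recall the Lickorish generators of $\Mod(S)$ \cite[Chapter 4]{FM}. They are the twists about the $a_i$, the $e_i$, and curves $u_1,\dots,u_{g-1}$. Here $u_i$ bounds a pair of pants with $a_i$ and $a_{i+1}$, and it meets each of $e_i$ and $e_{i+1}$ once. The curves $u_1,\dots,u_{g-2}$ lie in $Y$. We write $u=u_{g-1}$.

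Let $F$ be the surface $S$ cut along $a_g$. Let $\partial$ be the boundary component of $F$ that bounds a pair of pants with $a_{g-1}$ and $u$, and let $P$ be its pushing group. The genus of $F$ is $g-1\geq k+1$. By Proposition \ref{unip}, the group $P$ acts unipotently and $\gamma_mP$ acts trivially. Since $T_\partial\in P$ acts as $T_{a_g}$, the first assertion follows.

\medskip\noindent\textbf{Step 1.} \emph{The group $\Mod(S)$ is generated by $\Mod(X)$ and the image of $P$.}

Let $\Gamma$ be the subgroup that they generate. It contains $p=T_{a_{g-1}}T_u^{-1}$ and $T_{e_g}$. The twist $T_{a_{g-1}}$ commutes with $T_u$ and with $T_{e_g}$, so the braid relation gives
$$p\,T_{e_g}\,p^{-1}=T_u^{-1}T_{e_g}T_u=T_{e_g}T_uT_{e_g}^{-1}.$$
Hence $T_u\in\Gamma$, and then $T_{a_{g-1}}\in\Gamma$. The group $\Mod(Y)$ normalizes $P$ and centralizes $\Mod(X)$, so it normalizes $\Gamma$. Therefore $\Gamma$ contains the twists about all non-separating curves of $Y$. It thus contains all the Lickorish generators.

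\medskip\noindent\textbf{Step 2.} \emph{We have $[\gamma_{m-1}\Tor(Y),P]\subseteq\gamma_mP$ in $\Mod(F)$.}

Put $P_1=P$, $P_2=\gamma_2P\cdot\langle T_\partial\rangle$, and $P_i=\gamma_iP$ for $i\geq3$. By (F5) we have $P_1/P_2=H_1(\widehat F;\Z)$. The group $\Tor(Y)$ acts trivially on this quotient, because $Y$ has a single boundary component. It also centralizes $T_\partial$.

Since $T_\partial$ is central, the class of an $i$-fold commutator in $\gamma_iP/\gamma_{i+1}P$, for $i\geq2$, depends only on the classes of its entries in $P_1/P_2$. It follows that $[\Tor(Y),P_i]\subseteq P_{i+1}$ for all $i\geq1$. The three subgroups lemma then gives, by induction on $r$,
$$[\gamma_r\Tor(Y),P_i]\subseteq P_{i+r}\qquad\text{for all }r,i\geq1 .$$
Take $i=1$ and $r=m-1$, and note that $m\geq3$.

\medskip\noindent\textbf{Step 3.} Let $t\in\gamma_{m-1}\Tor(Y)$. By Step 2, the action of $t$ on $V$ commutes with that of $P$. It also commutes with that of $\Mod(X)$, since the supports are disjoint. By Step 1 it commutes with the action of all of $\Mod(S)$. Hence $\gamma_m\Tor(Y)=[\gamma_{m-1}\Tor(Y),\Tor(Y)]$ acts trivially.
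\end{proof}

To pass from nilpotence to symplectic composition factors, we use two known results.

\begin{itemize}
\item (Johnson \cite{JO}) In genus at least $3$, with at most one boundary component, the Torelli group is generated by the elements $T_xT_y^{-1}$, where $x$ and $y$ are disjoint, non-separating and homologous.
\item (Bass--Milnor--Serre \cite[\S16]{BMS}, Margulis \cite{MA}) For $h\geq2$, every representation of $\Sp_{2h}(\Z)$ agrees on a subgroup of finite index with a rational representation of $\Sp_{2h}(\C)$.
\end{itemize}

\begin{Lemma}\label{alg}
Let $F$ have genus at least $3$ and at most one boundary component. Let $V$ be a representation of $\Mod(F)$ on which the non-separating twists are unipotent and $\Tor(F)$ has nilpotent image. Then $\Tor(F)$ acts unipotently, and the composition factors of $V$ are symplectic.
\end{Lemma}

\begin{proof}
Each of Johnson's generators is a product of two commuting unipotent operators, so it is unipotent. The unipotent elements of a nilpotent linear group form a subgroup. By Kolchin's theorem, $\Tor(F)$ acts unipotently.

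Let $U$ be a composition factor. The subspace of $U$ fixed by the normal subgroup $\Tor(F)$ is non-zero and invariant, so it is all of $U$. Thus $U$ is a representation of the integral symplectic group, and it agrees with a rational representation on a subgroup of finite index. A non-separating twist acts unipotently in both representations, and some positive power of it acts in the same way in both. A unipotent operator is determined by any of its positive powers, so the twist itself acts in the same way in both. These twists generate $\Mod(F)$.
\end{proof}

We can now prove Theorem \ref{sub}. If $g=3$, then $\dim V\leq1$ and $V$ is trivial. If $g\geq4$, then $V$ has depth less than $g-2$ by Proposition \ref{depth}(i). Apply Proposition \ref{tor} with $k=g-2$, and then Lemma \ref{alg} with $F=Y$.\hfill$\square$

\subsection{The Torelli group of the closed surface}

We need the following generating set.

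\begin{thm}[Putman \cite{PU}]
Let $S$ be closed of genus $g\geq3$, with disjoint handles $X_1,\dots,X_g$. Then $\Tor(S)$ is generated by those of its elements that are supported in the complement of some $g-3$ of these handles.
\end{thm}

We prove Theorem \ref{class}. The hypothesis $3k(k+1)<2g$ implies $\lfloor g/k\rfloor\geq3$ and $k\leq g-2$. By Proposition \ref{depth}(ii), the representation $V$ has depth less than $k$. If $k=1$ it is trivial, so assume $k\geq2$. Put $m=\frac{k(k+1)}{2}$, so that $3m<g$.

The group $\gamma_m\Tor(S)$ is normally generated by the $m$-fold commutators of Putman's generators. The $m$ entries of such a commutator together involve at most $3m$ handles. So they are all supported in the complement $Y$ of one handle $X_l$. They act trivially on $H_1(Y;\Z)$, and hence their commutator lies in $\gamma_m\Tor(Y)$. By Proposition \ref{tor} it acts trivially on $V$.

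Thus $\Tor(S)$ has nilpotent image. The same proposition shows that non-separating twists are unipotent, and Lemma \ref{alg} completes the proof.\hfill$\square$

\subsection{The corollaries}

We prove Corollary \ref{artin}. The surface $S$ is a regular neighbourhood of curves $c_1,\dots,c_n$ that meet once or not at all, according to the Dynkin diagram. The generator $s_i$ of $\mathcal A(D_n)$ acts as $T_{c_i}$. Number the nodes so that $1$ and $2$ are the two ends of the fork and $3$ is the branch node.

One of the two arcs of $c_3$ between $c_1$ and $c_2$ meets no other curve. Hence $c_1$ and $c_2$ bound a pair of pants with a boundary component of $S$, and $s_1s_2^{-1}$ maps into the pushing group $P$ of that component. So does its normal closure $K$ in $\mathcal A(D_n)$, which is a free group of rank $n-1$ by Crisp and Paris \cite{CP}. By Theorem \ref{push} with $F=S$, a term of the lower central series of $K$ acts trivially. Every such term is non-trivial.\hfill$\square$

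\medskip

We prove Corollary \ref{local}. Let $\theta$ be the given representation, and let $S'$ be $S$ with an open disc around the base point removed. The group $\Mod(S')$ acts on $\pi_1(S)$. For each $\varphi\in\Mod(S')$ there is a matrix, unique up to a scalar, that conjugates $\theta$ to $\theta\circ\varphi$. Conjugation by these matrices is a representation of $\Mod(S')$ on $\mathrm{End}(\C^r)$, of degree $r^2$.

The pushing group acts on $\mathrm{End}(\C^r)$ through conjugation by the image of $\theta$. This action is unipotent by Theorem \ref{push}. It is also semisimple, because $\theta$ is irreducible and we are in characteristic zero. So it is trivial, the image of $\theta$ is scalar, and $r=1$. If $x$ and $y$ meet once, invariance under $T_y$ gives $\theta([x]\pm[y])=\theta([x])$. Hence $\theta([y])=1$ for every non-separating curve $y$, and $\theta$ is trivial.\hfill$\square$

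\end{document}
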